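# Random permutations are almost Ramanujan on $k$-tuples for $k$ up to $n^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r$ independent uniformly random permutations of $[n]$ act on $k$-tuples of distinct points. We prove that, for fixed $r\ge2$ and $\varepsilon>0$, with high probability all the resulting Schreier graphs with $k\le n^{1-\varepsilon}$ have nontrivial eigenvalues at most $2\sqrt{2r-1}+O_\varepsilon((\log r)^2/\sqrt r)$ in absolute value. A large constant degree therefore brings them within any prescribed distance of the Ramanujan bound. Cassidy obtained a near-optimal gap for $k\le n^{1/20-\varepsilon}$, and $k=n$ gives the Cayley graph of $S_n$. In every fixed degree $d\ge3$, we prove a near-optimal bound in the same range for random lifts of a base graph of large girth.

The proof uses no expansion in $1/n$. We show that an outlying eigenvalue is detected by nested ideals in the $C^*$-algebra of the free group. Two estimates for word maps with constants then show that these ideals act negligibly.

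**Contents.** 1. Introduction. 2. Background. 3. Proof of Theorem 1.5 from Theorem 1.4. 4. Proof of Theorem 1.4.

## 1 Introduction

### 1.1 Random regular graphs and word maps

For a $d$-regular graph $G$, write $\lambda(G)$ for the norm of its adjacency operator on the functions of mean zero. Large graphs satisfy the Alon–Boppana inequality $\lambda(G)\ge2\sqrt{d-1}-o(1)$ [17]. Friedman [10] proved that random regular graphs attain this value up to $o(1)$.

Let $\sigma_1,\dots,\sigma_r\in S_n$ be independent and uniform. Let $G_{n,r,k}$ be the $2r$-regular Schreier graph of their action on the set $[n]_k$ of $k$-tuples of distinct points. The case $k=1$ is Friedman's model, and $k=n$ is a random Cayley graph of $S_n$. Kassabov [15] constructed bounded-degree expanding Cayley graphs of $S_n$. Whether random generators give an *optimal* gap is a long-standing question [22, §6.2], and the parameter $k$ measures progress towards it.

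For fixed $k$, a uniform gap was proved in [11]. Hanany and Puder [14] gave a bound that approaches $2\sqrt{2r-1}$ when $r$ is large in terms of $k$. The optimal gap is due to Bordenave and Collins [3] for $k=2$, and to Chen, Garza-Vargas, Tropp and van Handel [8] for every fixed $k$. The closest earlier result to ours is the following.

**Theorem 1.1 (Cassidy [7]).** *Fix $r\ge2$, $\alpha<1/20$ and $\delta>0$. With high probability, $\lambda(G_{n,r,k})\le2\sqrt{2r-1}+\delta$ for all $k\le n^\alpha$.*

The exponent $1/12$ is quoted for this result in [8]. The method meets a natural obstacle at $k=\sqrt n$. A trace argument on about $n^k$ vertices needs words of length of order $k\log n$, and following $k$ points along such a word takes about $k^2\log n$ steps. Once this exceeds $n$, the trajectories can use every value of every permutation, and the rational formulas behind the method cease to apply. Our main theorem passes this obstacle and reaches every exponent below $1$.

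**Theorem 1.2.** *There is an absolute constant $C$ with the following property. Fix $\varepsilon\in(0,1)$ and $r\ge2$, and put*
$$B(r,\varepsilon)=2\sqrt{2r-1}+\frac{C(\log r)^2}{\varepsilon^4\sqrt r}.$$
*Then*
$$\mathbb P\Big[\max_{1\le k\le n^{1-\varepsilon}}\lambda(G_{n,r,k})\le B(r,\varepsilon)\Big]\longrightarrow1\qquad(n\to\infty).$$
*In particular, given $\varepsilon,\delta>0$, for every fixed $r\ge r_0(\varepsilon,\delta)$ we have, with high probability, $\lambda(G_{n,r,k})\le2\sqrt{2r-1}+\delta$ for all $k\le n^{1-\varepsilon}$.*

**Remark 1.3.** The degree is independent of $n$. When it grows like a power of the logarithm of the number of vertices, optimal bounds for Cayley graphs follow from matrix concentration [5]. Our error term tends to zero with $1/r$ rather than with $1/n$, so Theorem 1.2 does not contain Theorem 1.1 and says nothing for small $r$. We do not reach $k=n$, and we do not prove strong convergence.

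The probabilistic input concerns *words with constants*, as studied by Schneider and Thom [20]. Such a word of length $L\ge1$ is an expression
$$w=y_Lg_L\,y_{L-1}\cdots y_1g_1\,y_0,$$
where the $y_t\in S_n$ are fixed and each $g_t$ is a letter or the inverse of a letter. For $1\le t<L$, the constant $y_t$ is *critical* if $g_{t+1}=g_t^{-1}$. We call $w$ *$f$-reduced* if every critical constant has at most $f$ fixed points. Substituting independent uniform permutations for the letters makes $w$ a random permutation. The *level* of the irreducible representation of $S_n$ indexed by $\mu\vdash n$ is $n-\mu_1$.

**Theorem 1.4.** *Let $w$ be an $f$-reduced word with constants of length $L$.*

1. *If $j\ge1$ is an integer and $jL\le n/2$, then $\mathbb E[\operatorname{fix}(w)^j]\le\big(4L(f+jL)\big)^j$.*
2. *Let $\eta\in(0,1)$, $n\ge n_0(L,\eta)$ and $f\le n^{1-\eta}$. If $\rho$ is irreducible of level $j$, with $1\le j\le n^{1-\eta}$, then $\|\mathbb E\,\rho(w)\|\le n^{-\eta j/20}$.*

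### 1.2 Irreducible representations and lifts

We prove Theorem 1.2 one irreducible representation at a time, over a general base graph. Let $\Gamma$ be a fixed finite $d$-regular graph, with loops and multiple edges allowed. Orient its edges, and attach an independent uniform $\sigma_e\in S_n$ to each edge $e$. For a unitary representation $(\rho_V,V)$ of $S_n$, let $A_V$ be the adjacency operator of $\Gamma$ twisted by the matrices $\rho_V(\sigma_e)$. Let $\mathcal R_n$ be the set of irreducible representations with level in $[1,n^{1-\varepsilon}]$.

**Theorem 1.5.** *Fix $\varepsilon\in(0,1)$.*

1. *If $\Gamma$ is a bouquet of $r\ge2$ loops, then with high probability $\max_{V\in\mathcal R_n}\|A_V\|\le B(r,\varepsilon)$.*
2. *For every $d\ge3$ and $\delta>0$ there is $g_0=g_0(d,\delta,\varepsilon)$ such that, if $\Gamma$ has girth at least $g_0$, then with high probability $\max_{V\in\mathcal R_n}\|A_V\|\le2\sqrt{d-1}+\delta$.*

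The mean-zero functions on $[n]_k$ decompose into irreducibles of levels $1,\dots,k$. So part 1 implies Theorem 1.2. Part 2 bounds the new eigenvalues of the random lift of $\Gamma$ with fibre $[n]_k$. It applies in every degree, including $d=3$.

The proof also gives information about the Cayley graph itself.

**Theorem 1.6.** *Fix $r\ge2$ and $\varepsilon\in(0,1)$. With high probability, the proportion of eigenvalues of $G_{n,r,n}$ that exceed $B(r,\varepsilon)$ in absolute value is at most $\exp(-n^{1-\varepsilon})$.*

### 1.3 Overview of paper

After the background in §2, we deduce Theorems 1.5 and 1.6 from Theorem 1.4 in §3. Theorem 1.4 is proved in §4. The deduction has three steps.

First, an outlying eigenvalue survives the deletion of some generator with little loss. Restore the generator. Either it acts freely on the outlying vectors, and the outlier was already present without it, or some word $w$ involving it moves outlying vectors towards outlying vectors. The second case is recorded by a nonzero product $xwx'$, where $x$ and $x'$ detect outliers. Nesting such products $m$ times costs only $O(m^2/\sqrt r)$ in the eigenvalue.

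Second, nested products can be approximated by combinations of words in which successive generators are increasingly rare. These words can have length greater than $n^{1-\varepsilon}$, yet their last generators occur so seldom that trajectories do not exhaust them. This saves a small power of $n^k$ in the approximate rank of a nested product at level $k$.

Third, each further nesting multiplies the exponent of the saving by a fixed factor. After $O_\varepsilon(\log r)$ nestings the approximate rank is less than one.

Several ingredients have classical sources. Combining a girth estimate with a rank or multiplicity argument goes back to Sarnak–Xue [19] and Bourgain–Gamburd [4]. The third step is a relative of Gowers's argument for quasirandom groups [13]. Revealing permutations along trajectories is the method of Broder and Shamir [6], used for girth in [12, 9]. The operator in §2.3 comes from the Ihara–Bass formula [2], and Lemma 3.1 adapts the standard norm computation on trees (compare [1]). Bounds whose error depends on the degree appear, for $k=1$, in Puder's work [18].

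## 2 Background

**A note on notation.** "With high probability" means with probability tending to $1$ as $n\to\infty$. From now on $C$ denotes a constant that may change from line to line. It may depend on fixed data such as $\Gamma$, a word or an approximation error, but never on $n,k,j$ or the parameter $N$ used below.

### 2.1 Symmetric group

By Young's rule, the irreducible constituents of $(\mathbb C^n)^{\otimes k}$ are exactly those of level at most $k$. We use the following consequences.

- The dimensions of the irreducibles of level at most $k$ sum to at most $n^k$.
- If $V$ has level $k$, the constituents of $\operatorname{End}(V)\cong V\otimes V$ have level at most $2k$.
- Every irreducible of level $j$ occurs in the space $\mathcal H_j$ of functions on $[n]^j$ that are supported on $[n]_j$ and sum to zero in each coordinate.

For the last statement, note that such a representation does not occur in $(\mathbb C^n)^{\otimes(j-1)}$. The space $\mathcal H_j$ is the one used in [7, §2.4], following Sam and Snowden [21]. There are at most $2^k$ irreducibles of level $k$.

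Applying Theorem 1.4(2) to $gyg^{-1}$ and using Schur's lemma gives, for $n$ large and $V$ of level $1\le k\le n^{1-\eta}$,
$$|\chi_V(y)|\le n^{-\eta k/20}\dim V\qquad\text{if }\operatorname{fix}(y)\le n^{1-\eta}.\tag{2.1}$$
Sharper character bounds are due to Larsen and Shalev [16].

### 2.2 $C^*$-algebras of free groups

Let $E$ be the edge set of $\Gamma$. For $S\subseteq E$, let $F_S$ be the free group on $S$. Its full $C^*$-algebra $C^*(F_S)$ is a subalgebra of $C^*(F_E)$, with norm $\|\cdot\|$. All ideals are closed and two-sided.

For $M\in\mathbb C[F_E]$, write $\|M\|_{\rm reg}$ for its norm in the regular representation, and $\|M\|_1,\|M\|_2$ for the norms of its coefficient sequence. Then
$$\|M\|_2\le\|M\|_{\rm reg}\le\|M\|\le\|M\|_1.$$
The substitution $e\mapsto\sigma_e$ turns a unitary representation $\rho_V$ of $S_n$ into a random representation of $C^*(F_E)$, again denoted $\rho_V$. If $x\in C^*(F_S)$, then $\rho_V(x)$ depends only on $(\sigma_e)_{e\in S}$.

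For a matrix $X$, let $\operatorname{rk}_t(X)$ be the number of its singular values exceeding $t$. We have
$$\operatorname{rk}_{s+t}(X+Y)\le\operatorname{rk}_s(X)+\operatorname{rk}_t(Y),\qquad \operatorname{rk}_t(X)\le t^{-2}\|X\|_{\rm HS}^2.\tag{2.2}$$
Multiplication by a contraction does not increase $\operatorname{rk}_t$.

### 2.3 Graphs

Put $q=d-1\ge2$. Write $e^-$ and $e^+$ for the tail and head of $e$, and $u_{vv'}$ for the matrix units indexed by the vertices of $\Gamma$. For $S\subseteq E$, define
$$A_S=\sum_{e\in S}\big(u_{e^+e^-}\otimes e+u_{e^-e^+}\otimes e^{-1}\big).$$
Thus $A_V=\rho_V(A_E)$. Let $\Delta_S$ be the diagonal matrix of vertex degrees in the subgraph with edge set $S$, counting loops twice. For $\beta\ge1$, put
$$H_S^\pm(\beta)=\beta+\frac{\Delta_S-1}{\beta}\mp A_S.$$
For either sign, direct calculation gives
$$H_S(\beta)-H_S(\beta')=(\beta-\beta')\Big(1-\frac{\Delta_S-1}{\beta\beta'}\Big),\tag{2.3}$$
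$$\sum_{e\in S}H_{S\setminus e}(\beta)=(|S|-1)H_S(\beta)+\beta-\beta^{-1}.\tag{2.4}$$

**Definition 2.1.** A unitary representation $\pi$ is *$(S,\beta)$-tame* if $\pi(H_S^\pm(\beta))\ge0$ for both signs.

Tameness says that the negative parts of these two operators vanish. It therefore passes to invariant subspaces, and to the closed span of any family of tame invariant subspaces. For $S=E$ it says that
$$\|\pi(A_E)\|\le\beta+\frac q\beta=2\sqrt q+\frac{(\beta-\sqrt q)^2}{\beta}.\tag{2.5}$$

## 3 Proof of Theorem 1.5 from Theorem 1.4

Throughout this section, set
$$\eta=\varepsilon/4,\qquad m_1=\lceil16/\varepsilon\rceil,\qquad \tau=\frac{1-\varepsilon/2}{m_1+2}.$$
Since $\tau<\varepsilon/16$, we have $(m_1+6)\tau<1-\eta$.

### 3.1 Ideals that detect outliers

This subsection is deterministic.

**Lemma 3.1.** *Let $\beta\ge1$ and $S'\subseteq S$, and let $\pi$ be a unitary representation of $F_S$. Let $\mathcal K$ be a closed $F_{S'}$-invariant subspace that is $(S',\beta)$-tame. Suppose that $\pi(w)\mathcal K\perp\mathcal K$ for every $w\in F_S\setminus F_{S'}$. Then the closed span of the translates of $\mathcal K$ is $(S,\beta)$-tame.*

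*In particular, the regular representation is $(S,\beta)$-tame. If $S$ is a forest, every representation is $(S,\beta)$-tame.*

*Proof.* The span is the orthogonal sum of the translates $\pi(c)\mathcal K$ over $c\in F_S/F_{S'}$. Write a vector in the domain of $\pi(A_S)$ as $(\xi_{v,c})$, where $v$ is a vertex of $\Gamma$. The quadratic form of $\pi(A_S)$ is
$$\sum_{e\in S}\sum_c2\operatorname{Re}\langle\pi(e)\xi_{e^-,c},\xi_{e^+,ec}\rangle.$$
The terms with $e\in S'$ and $c$ the trivial coset make up the form of $\pi(A_{S'})$ on $\mathcal K$. The remaining pairs $(c,ec)$ are the edges of a tree rooted at the trivial coset. Bound the absolute value of each remaining term by
$$\beta^{-1}\|\xi_{\rm parent}\|^2+\beta\|\xi_{\rm child}\|^2.\tag{3.1}$$

For a nontrivial coset $c$, the component $\xi_{v,c}$ appears in $\Delta_S(v)$ terms, at most once as a child. Its total coefficient is at most $\beta+(\Delta_S(v)-1)/\beta$. For the trivial coset, it appears as a parent in $\Delta_S(v)-\Delta_{S'}(v)$ terms. Adding the tameness bound on $\mathcal K$ gives the same total coefficient. This proves the first assertion.

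For the regular representation, take $S'=\varnothing$ and $\mathcal K=\mathbb C\delta_1$. For a forest, root each component and apply (3.1) to its edges. ∎

Call a sequence $\sqrt q<\beta_0<\dots<\beta_m$ *admissible* if the following holds for all $1\le i\le m$ and $S\subseteq E$: a representation of $F_S$ that is $(S\setminus e,\beta_{i-1})$-tame for every $e\in S$ is $(S,\beta_i)$-tame.

**Lemma 3.2.**

1. *If $\Gamma$ is a bouquet, then $\beta_i=\sqrt q+4(i+1)$ is admissible for every $m$.*
2. *For $h>0$, the sequence $\beta_i=\sqrt q+h(1+i/m)$ is admissible if the girth of $\Gamma$ is large enough in terms of $d,h,m$.*

*Proof.* Put $\beta=\beta_i$, $\beta'=\beta_{i-1}$ and $s=|S|$. If $s\ge2$, the hypothesis and (2.4) give $\pi(H_S^\pm(\beta'))\ge-\beta'/(s-1)$. By (2.3), it suffices to have
$$(\beta-\beta')\Big(1-\frac{\|\Delta_S\|-1}{\beta\beta'}\Big)\ge\frac{\beta'}{s-1}.\tag{3.2}$$

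For part 1, put $t=2s-1$. If $t\le\beta$, every representation is tame, because $\|A_S\|\le t+1\le\beta+t/\beta$. Otherwise $\beta<t\le q$, and (3.2) reads
$$2(t-1)\Big(1-\frac t{\beta\beta'}\Big)\ge\beta'.$$
The left side is concave in $t$, so we check the endpoints. At $t=\beta$ it is at least $\beta-1\ge\beta'$. At $t=q$ it is at least $2(q-1)(\beta'-\sqrt q)/\beta'$. If $\beta'\le2\sqrt q$, then
$$2(q-1)(\beta'-\sqrt q)\ge8(q-1)\ge4q\ge\beta'^2.$$
If $\beta'>2\sqrt q$, then $2(q-1)(\beta'-\sqrt q)\ge(q-1)\beta'\ge\beta'^2$, since $q>\beta$.

For part 2, if $s$ is less than the girth, then $S$ is a forest and Lemma 3.1 applies. Otherwise (3.2) holds for large girth, since its left side is at least $(h/m)(1-q/\beta_0^2)$. ∎

**Definition 3.3.** A *flag of length $i$* is a chain $S_0\subsetneq\dots\subsetneq S_i$ of subsets of $E$. Its *top* is $S_i$. Given $\beta_0>\sqrt q$, we attach to it an ideal $I(S_0,\dots,S_i)$ of $C^*(F_{S_i})$.

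- $I(S_0)$ is generated by the matrix entries of the negative parts of $H_{S_0}^\pm(\beta_0)$.
- For $i\ge1$, $I(S_0,\dots,S_i)$ is generated by the products $xwx'$ with $x,x'\in I(S_0,\dots,S_{i-1})$ and $w\in F_{S_i}\setminus F_{S_{i-1}}$.

**Proposition 3.4.** *Let $\beta_0,\dots,\beta_m$ be admissible and let $i\le m$. Let $\pi$ be a unitary representation of $F_S$ that vanishes on the ideal of every flag of length $i$ with top contained in $S$. Then $\pi$ is $(S,\beta_i)$-tame.*

*Proof.* We use induction on $i$ and, for fixed $i$, on $|S|$. For $i=0$, the flag $(S)$ gives the conclusion.

Let $i\ge1$, and let $\mathcal H$ be the space of $\pi$. Consider a flag $\mathbf S$ of length $i-1$ whose top $S'$ is a proper subset of $S$. Let $\mathcal K$ be the closed span of $\pi(I(\mathbf S))\mathcal H$. It is invariant under $F_{S'}$.

Appending $S$ to $\mathbf S$ gives a flag of length $i$. Hence $\pi(x^*wx')=0$ for all $x,x'\in I(\mathbf S)$ and $w\in F_S\setminus F_{S'}$. This says that $\pi(w)\mathcal K\perp\mathcal K$. By induction on $|S|$, the restriction of $\pi$ to $F_{S'}$ is $(S',\beta_i)$-tame. Lemma 3.1 now shows that the $F_S$-invariant subspace generated by $\mathcal K$ is $(S,\beta_i)$-tame.

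Let $\mathcal H_0$ be the closed span of these invariant subspaces over all such $\mathbf S$. It is $(S,\beta_i)$-tame. Each ideal $I(\mathbf S)$ maps $\mathcal H$ into $\mathcal H_0$ and preserves $\mathcal H_0^\perp$, so it vanishes on $\mathcal H_0^\perp$. By induction on $i$, the space $\mathcal H_0^\perp$ is $(S\setminus e,\beta_{i-1})$-tame for every $e\in S$. By admissibility it is $(S,\beta_i)$-tame. ∎

### 3.2 Sparse words

Fix a flag $(S_0,S_1,\dots)$. For real $N\ge1$, let $\mathcal W_0(N)$ be the set of reduced words in $F_{S_0}$ of length at most $N^2$. For $i\ge1$, let $\mathcal W_i(N)$ be the set of reduced words in $F_{S_i}$ such that

- at most $N$ letters lie outside $S_{i-1}^{\pm1}$, and
- every maximal subword in the letters $S_{i-1}^{\pm1}$ belongs to $\mathcal W_{i-1}(N)$.

These sets increase with $N$, exhaust $F_{S_i}$, and are closed under inversion. Words in $\mathcal W_i(N)$ have length at most $3^iN^{i+2}$. Also,
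$$\mathcal W_i(N)\,\mathcal W_i(N')\subseteq\mathcal W_i(N+N').\tag{3.3}$$
Indeed, after a product is reduced, at most one of its maximal $S_{i-1}$-subwords is new, and that one is a product of two old ones. So (3.3) follows by induction on $i$.

**Lemma 3.5.** *Fix a flag of length $i\le m_1$ and a constant $C_0\ge1$, and put $N=n^\tau$. With high probability, every nontrivial word in $\mathcal W_i(C_0N)$ evaluates to a permutation with at most $n^{1-\eta}$ fixed points.*

*Proof.* We prove the bound $O(N^{i+6})$ by induction on $i$. It suffices because $(m_1+6)\tau<1-\eta$.

There are at most $\exp(C_1N^{i+2})$ words to consider, for some constant $C_1$. Put $j=\lceil2C_1N^{i+2}\rceil$. If $jL\le n/2$, Theorem 1.4(1) and Markov's inequality show that an $f$-reduced word of length $L$ has more than $12L(f+jL)$ fixed points with probability at most $3^{-j}$. This is small enough for a union bound.

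For $i=0$, we have $L=O(N^2)$ and no critical constants. Taking $f=0$ gives the bound $O(N^6)$.

For $i\ge1$, condition on $(\sigma_e)_{e\in S_{i-1}}$ satisfying the inductive bound. Words in $F_{S_{i-1}}$ are already covered. Every other word is a word with constants, of length $L=O(N)$, in the letters $S_i\setminus S_{i-1}$. Its critical constants are values of nontrivial words in $\mathcal W_{i-1}(C_0N)$, so we may take $f=O(N^{i+5})$. Then $L(f+jL)=O(N^{i+6})$.

In both cases $jL=o(n)$, as required. ∎

### 3.3 Approximation by sparse words

**Definition 3.6.** Fix a flag of length $i$. An element $x\in C^*(F_{S_i})$ is *$K$-sparse* if, for every $\kappa>0$, there is $C$ such that the following holds for all large real $N$. Some $M\in\mathbb C[F_{S_i}]$ supported on $\mathcal W_i(CN)$ satisfies
$$\|x-M\|\le\kappa,\qquad\|M\|_{\rm reg}\le Ce^{-N^{i+2}},\qquad\|M\|_1\le Ce^{KN^{i+2}}.$$
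We call $M$ an *approximant with parameter $N$*.

The $K$-sparse elements form a closed subspace. By (3.3), this subspace is stable under multiplication by group elements on either side. It is therefore an ideal. Put
$$\theta=\frac{(\beta_0-\sqrt q)^2}{\beta_0},\qquad R=\beta_0+2d,\qquad K_0=\frac{8R^2}{\theta^2}.$$

**Proposition 3.7.** *Every element of $I(S_0,\dots,S_i)$ is $37^iK_0$-sparse.*

*Proof.* It suffices to treat the generators of the ideal.

*The case $i=0$.* Let $H=H_{S_0}^\pm(\beta_0)$. By Lemma 3.1 with $\beta=\sqrt q$ and by (2.3), we have $H\ge\theta$ in the regular representation.

Define the row norm of a matrix over $\mathbb C[F_E]$ to be the largest sum of the $\ell^1$-norms of the entries in a row. This norm is submultiplicative, and $H$ has row norm at most $R$. So $T=(R-H)/(2R)$ satisfies $0\le T\le1$, and both $T$ and $1-T$ have row norm at most $1$.

Put $\ell=\lceil K_0N^2\rceil$, and consider the polynomial
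$$b(t)=\mathbb P\Big[\operatorname{Bin}(\ell,t)\ge\Big(\frac12-\frac\theta{4R}\Big)\ell\Big].$$
Hoeffding's inequality gives $b\le e^{-N^2}$ on $[0,\frac12-\frac\theta{2R}]$ and $1-b\le e^{-N^2}$ on $[\frac12,1]$. Writing $H_-$ for the negative part of $H$, we obtain
$$\|b(T)\|_{\rm reg}\le e^{-N^2},\qquad\|H_--H_-b(T)\|\le Re^{-N^2}.$$
The matrix $b(T)$ involves words of length at most $\ell$ and has row norm at most $2^\ell$. Choose a fixed matrix $Z$ over $\mathbb C[F_{S_0}]$ within $\kappa/2$ of $H_-$. The entries of $Zb(T)$ are the required approximants.

*The inductive step.* Let $i\ge1$ and $K=37^{i-1}K_0\ge1$. Let $y=xwx'$ be a generator. We may assume that $\|x\|,\|x'\|\le1$, and that $w$ begins and ends with letters outside $S_{i-1}^{\pm1}$.

Fix $\kappa\in(0,1)$. Choose a real polynomial $p$ of degree $a\ge1$ such that
$$tp(t)^2<1,\qquad\sqrt t\,|1-tp(t)^2|<\kappa\qquad(0\le t\le1).$$
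A close enough approximation to $(t+\kappa^2)^{-1/2}$ will do. Set
$$P=p(y_1^*y_1)\,y_2^*y_2\,p(y_1^*y_1).$$
If $y_1=y_2=y$, then $\|P\|<1$ and $\|y(1-P)\|<\kappa$. By continuity, for all $y_1,y_2$ sufficiently close to $y$,
$$0\le P\le1,\qquad\|y(1-P)\|\le\kappa.\tag{3.4}$$

Take $y_\nu=M_\nu wM_\nu'$ for $\nu=1,2$. Here $M_1,M_1'$ are approximants to $x,x'$ with parameter $N/a$, and $M_2,M_2'$ are approximants with parameter $N$. Their errors are at most $1$, are independent of $N$, and are small enough for (3.4). The smaller parameter will keep the degree $a$ out of the final exponent.

Let $L=\lceil N\rceil$ and $b(t)=\mathbb P[\operatorname{Bin}(3L,t)\ge L]$. The monomials of $b$ have degrees between $L$ and $3L$, and its coefficients have absolute sum at most $27^L$. On $[0,1]$ we have $0\le b\le1$ and $(1-b(t))^2\le4(1-t)^2+o(1)$, uniformly as $N\to\infty$. Hence
$$\|y-yb(P)\|\le2\kappa+o(1).\tag{3.5}$$

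Expand $b(P)$ as a polynomial in $y_1^*y_1$ and $y_2^*y_2$. We obtain a linear combination, with coefficients of absolute sum at most $C^N$, of products
$$c_0w^{-1}c_1w\,c_2w^{-1}\cdots w\,c_{2l},\qquad l\le CN.\tag{3.6}$$
Each $c_t$ is a product of one or two of the approximants and their adjoints. Thus it is supported on $\mathcal W_{i-1}(CN)$, and
$$\|c_t\|\le4,\qquad\|c_t\|_{\rm reg}\le Ce^{-(N/a)^2}.$$

Put $F=N^{i+1}$. At least $L$ of the factors in (3.6) equal $M_2^*M_2$, which has regular norm at most $Ce^{-2F}$. The product contains at most $12L$ approximants with parameter $N$, and at most $24aL$ with parameter $N/a$. The latter have $\ell^1$-norm at most $Ce^{KF/a}$. Therefore
$$\prod_t\|c_t\|_{\rm reg}\le C^Ne^{-2LF},\qquad\prod_t\|c_t\|_1\le C^Ne^{36KLF}.$$

Now delete the coefficient of the identity from every $c_t$, and call the resulting linear combination $\widetilde M$. A deleted coefficient has absolute value at most $\|c_t\|_{\rm reg}$. So the deletion at most doubles $\|c_t\|$ and $\|c_t\|_{\rm reg}$, and does not increase $\|c_t\|_1$. Telescoping each product gives
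$$\|\widetilde M-b(P)\|\le C^Ne^{-(N/a)^2}=o(1).$$
For large $N$ we also have
$$\|\widetilde M\|_{\rm reg}\le e^{-N^{i+2}},\qquad\|\widetilde M\|_1\le e^{37KN^{i+2}}.$$
After the deletion, every word arising from (3.6) is reduced as written. Thus $\widetilde M$ is supported on $\mathcal W_i(CN)$.

Finally, choose a fixed $z\in\mathbb C[F_{S_i}]$ with $\|y-z\|\le\kappa$. By (3.5), $\|y-z\widetilde M\|\le4\kappa$ for large $N$. So $y$ is $37K$-sparse. ∎

### 3.4 Reducing the rank

**Definition 3.8.** Let $\gamma>0$. An element $x\in C^*(F_E)$ is *$\gamma$-thin* if, for every $t>0$, there is $C$ such that with high probability
$$\operatorname{rk}_t(\rho_V(x))\le Cn^{-\gamma k}\dim V$$
simultaneously for all $V\in\mathcal R_n$, where $k$ is the level of $V$.

By (2.2), the $\gamma$-thin elements form an ideal.

**Lemma 3.9.** *Let $K\ge1$. An element that is $K$-sparse for a flag of length $m_1$ is $\gamma$-thin, with $\gamma=\eta/(60K)$.*

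*Proof.* Let $x$ be such an element and fix $t>0$. For $1\le k\le n^{1-\varepsilon}$, define $N_k$ by $N_k^{m_1+2}=\gamma k\log n$. These parameters tend to infinity uniformly in $k$, and $N_k\le n^\tau$ for large $n$.

Let $M$ be an approximant to $x$ with error $t/2$ and parameter $N_k$. By (3.3), $M^*M$ is supported on $\mathcal W_{m_1}(Cn^\tau)$, with $C$ independent of $k$. On the event of Lemma 3.5, the character bound (2.1) applies to every nontrivial word in this support. For $V$ of level $k$, it gives
$$\frac{\|\rho_V(M)\|_{\rm HS}^2}{\dim V}\le\|M\|_2^2+\|M\|_1^2\,n^{-\eta k/20}\le C\big(n^{-2\gamma k}+n^{2K\gamma k-\eta k/20}\big)\le Cn^{-\gamma k}.$$
Since $\operatorname{rk}_t(\rho_V(x))\le\operatorname{rk}_{t/2}(\rho_V(M))$, the lemma follows from (2.2). ∎

**Lemma 3.10.** *Let $x,x'\in C^*(F_S)$ be $\gamma$-thin, and let $w\in F_E\setminus F_S$. Then $xwx'$ is $(1+\eta/160)\gamma$-thin.*

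*Proof.* Assume $\|x\|,\|x'\|\le1$ and fix $t>0$. Let $V\in\mathcal R_n$ have level $k$ and dimension $D$, and write $\rho=\rho_V$.

Let $\Pi$ project onto the right singular vectors of $\rho(x)$ with singular value above $t/4$. Let $\Pi'$ project onto the left singular vectors of $\rho(x')$ with singular value above $t/4$. Then $\rho(xwx')$ is within $t/2$ of $\rho(x)\Pi\rho(w)\Pi'\rho(x')$, so
$$\operatorname{rk}_t(\rho(xwx'))\le4t^{-2}\|\Pi\rho(w)\Pi'\|_{\rm HS}^2.\tag{3.7}$$

Condition on $(\sigma_e)_{e\in S}$. This determines $\Pi$ and $\Pi'$. With high probability, for all $V$ both have trace at most $\alpha D$, where $\alpha=Cn^{-\gamma k}$. Also with high probability, $w$ becomes an $n^{1-\eta}$-reduced word with constants in the remaining letters, by Lemma 3.5 for the flag $(S)$. Assume both events hold.

Write $\operatorname{Ad}$ for the conjugation action of $S_n$ on $\operatorname{End}(V)$. Averaging over the remaining letters,
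$$\mathbb E\|\Pi\rho(w)\Pi'\|_{\rm HS}^2=\langle\Pi,\mathbb E[\operatorname{Ad}(w)]\,\Pi'\rangle.$$
Let $\Pi_\mu$ be the $\mu$-isotypic component of $\Pi$, and let $D_\mu$ be the dimension of the irreducible $\mu$. For $g\in S_n$, the number $\langle\operatorname{Ad}(g)\Pi,\Pi\rangle$ is nonnegative. By Schur's lemma, its average over $g$ is $(\operatorname{tr}\Pi)^2/D$. Hence
$$\|\Pi_\mu\|_{\rm HS}^2=\frac{D_\mu}{n!}\sum_g\chi_\mu(g)\langle\operatorname{Ad}(g)\Pi,\Pi\rangle\le D_\mu^2\alpha^2D.$$
The same holds for $\Pi'$.

Put $j=\lceil\gamma k/4\rceil\ge1$. By §2.1, the components of level less than $j$ have total squared norm at most $n^{2(j-1)}\alpha^2D$. The remaining components have levels between $j$ and $2k\le n^{1-\eta}$. On them, $\mathbb E[\operatorname{Ad}(w)]$ has norm at most $n^{-\eta j/20}$, by Theorem 1.4(2). Consequently
$$\mathbb E\|\Pi\rho(w)\Pi'\|_{\rm HS}^2\le\alpha D\big(n^{2(j-1)}\alpha+n^{-\eta j/20}\big)\le CDn^{-(1+\eta/80)\gamma k}.$$

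By Markov's inequality, $\|\Pi\rho(w)\Pi'\|_{\rm HS}^2$ exceeds $Dn^{-(1+\eta/160)\gamma k}$ with conditional probability at most $Cn^{-\eta\gamma k/160}$. Summing over $V$ gives at most
$$C\sum_{k\ge1}2^kn^{-\eta\gamma k/160}=o(1).$$
Together with (3.7), this proves the lemma. ∎

### 3.5 Obtaining the bound

*Proof of Theorem 1.5.* Given $\beta_0$, put $\gamma_0=\eta/(60\cdot37^{m_1}K_0)$. Let $m_2$ be the least integer with $(1+\eta/160)^{m_2}\gamma_0>1$, and put $m=m_1+m_2$. With an absolute implied constant,
$$m=O\big(\varepsilon^{-1}(\varepsilon^{-1}+\log K_0)\big).\tag{3.8}$$
In particular, $m$ depends only on $d$, $\beta_0$ and $\varepsilon$.

By Proposition 3.7 and Lemma 3.9, the ideal of any flag of length $m_1$ consists of $\gamma_0$-thin elements. Applying Lemma 3.10 $m_2$ times, the ideal of any flag of length $m$ consists of $\gamma$-thin elements, where $\gamma=(1+\eta/160)^{m_2}\gamma_0>1$. The same then holds for the ideal $J$ of $C^*(F_E)$ generated by the ideals of all flags of length $m$.

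Since $\dim V\le n^k$, the bound in Definition 3.8 is less than $1$ for large $n$. Therefore
$$\max_{V\in\mathcal R_n}\|\rho_V(x)\|\longrightarrow0\quad\text{in probability, for every }x\in J.\tag{3.9}$$

Suppose that $\beta_0,\dots,\beta_m$ is admissible. Apply Proposition 3.4 to a faithful representation of $C^*(F_E)/J$. It shows that the entries of the negative parts of $H_E^\pm(\beta_m)$ belong to $J$. By (3.9) and (2.5), for every $t>0$ we have, with high probability,
$$\max_{V\in\mathcal R_n}\|A_V\|\le2\sqrt q+\frac{(\beta_m-\sqrt q)^2}{\beta_m}+t.\tag{3.10}$$

For part 1, take $\beta_i=\sqrt q+4(i+1)$, which is admissible by Lemma 3.2(1). Then $K_0=O(r^3)$, so $m=O(\varepsilon^{-2}\log r)$ by (3.8). For small $t$, the right side of (3.10) is at most $2\sqrt q+16(m+1)^2/\sqrt q$. This is at most $B(r,\varepsilon)$ for a suitable absolute constant.

For part 2, choose $h>0$ with $4h^2<\delta\sqrt q$, and put $\beta_0=\sqrt q+h$. This determines $m$ independently of $\Gamma$. By Lemma 3.2(2), the sequence $\beta_i=\sqrt q+h(1+i/m)$ is admissible once the girth is at least some $g_0(d,\delta,\varepsilon)$. Now (3.10) gives the result. ∎

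*Proof of Theorem 1.6.* Let $\Gamma$ be the bouquet, and keep the choices made for part 1. Let $\rho$ be the regular representation of $S_n$. Call $x$ *small* if, for every $t>0$, there is $C$ such that with high probability
$$\operatorname{rk}_t(\rho(x))\le C\,n!\exp(-n^{1-\varepsilon/2}).$$
The small elements form an ideal.

Let $x$ be sparse for a flag of length $m_1$, and take an approximant $M$ with error $t/2$ and parameter $n^\tau$. By Lemma 3.5, with high probability no nontrivial word in the support of $M^*M$ evaluates to the identity. Then
$$\|\rho(M)\|_{\rm HS}^2=n!\,\|M\|_2^2\le C\,n!\exp(-2n^{1-\varepsilon/2}),$$
so $x$ is small. The ideal $J$ lies in the ideal generated by such elements. Hence the negative parts of $H_E^\pm(\beta_m)$ are small. This bounds the number of eigenvalues of $\rho(A_E)$ whose absolute value exceeds the right side of (3.10), and the theorem follows. ∎

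## 4 Proof of Theorem 1.4

### 4.1 Overview of proof

We follow points through $w$, revealing values of the random permutations only when they are needed. A *step* is the application of one letter $g_t$. It is *free* if the required value has not yet been revealed.

We follow $j$ points, so there are at most $jL\le n/2$ steps. Conditionally on the past, a free step lands uniformly on a set of at least $n/2$ points.

For part 1 we follow the points one after another. For part 2 we move them together and show that most of their last steps are free. Those last steps supply the cancellation.

### 4.2 Fixed points

Choose $j$ independent uniform starting points. The probability that $w$ fixes all of them is $\mathbb E[(\operatorname{fix}(w)/n)^j]$. We bound the probability that one point $x$ is fixed, conditionally on the earlier trajectories.

At each moment, let $Z$ be the set of starting and landing points of the steps taken so far, together with the starting point of the current step. Then $|Z|\le2jL$.

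The first step from $x$ fails to be free with probability at most $2jL/n$. Suppose that step $t<L$ is free and lands at $z$. Step $t+1$ can fail to be free only if $y_tz\in Z$, or if $y_t$ is critical and fixes $z$. This has conditional probability at most $2(2jL+f)/n$. Finally, a free last step lands at $y_L^{-1}x$ with probability at most $2/n$.

The conditional probability that $x$ is fixed is therefore at most
$$\frac{2jL+2(L-1)(2jL+f)+2}{n}\le\frac{4L(f+jL)}n.$$
Multiplying these bounds over the $j$ points proves part 1. ∎

### 4.3 Most last steps are free

Now $L$ and $\eta$ are fixed, $f,j\le n^{1-\eta}$, and $n$ is large. Constants depend only on $L$.

Fix $X\in[n]_j$. Move its points in $L$ rounds. In round $t$, the points $a=1,\dots,j$ take their $t$-th steps in order.

**Lemma 4.1.** *With probability at least $1-C^jn^{-\eta j/4}$, more than $j/2$ of the steps in round $L$ are free.*

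*Proof.* Let $Z$ be the set of starting and landing points of the steps taken so far, together with the starting points of all steps in the current round. Again $|Z|\le2jL$.

Call a free step in round $t<L$, landing at $z$, *bad* if
$$y_tz\in Z,\qquad\text{or}\quad z\in y_tZ,\qquad\text{or}\quad y_t\text{ is critical and fixes }z.$$
Conditionally on the past, a step is bad with probability at most $2(4jL+f)/n\le10Ln^{-\eta}$. Hence the probability of at least $j/4$ bad steps is at most $2^{jL}(10Ln^{-\eta})^{j/4}$.

All steps in round $1$ are free. So if the last step of point $a$ is not free, there is $t<L$ such that its step $t$ is free and its step $t+1$ is not. Write $z_b$ for the landing point of point $b$ in round $t$.

The other steps of round $t+1$ apply the same letter to different points, so they cannot reveal the value needed by $a$. That value was thus revealed by the end of round $t$. If $y_tz_a$ belonged to $Z$ when $a$ took step $t$, then that step was bad. Otherwise $y_t$ is critical and $y_tz_a=z_b$ for some $b\ge a$ whose step $t$ was free. If $b=a$, the step of $a$ was bad. If $b>a$, then $z_b\in y_tZ$ when $b$ moved, so the step of $b$ was bad.

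Each bad step accounts in this way for at most two points. Fewer than $j/4$ bad steps therefore leave more than $j/2$ free steps in round $L$. ∎

### 4.4 Cancellation in the last step

Let $\mathsf E_a$ be the operator that averages a function on $[n]^j$ over coordinate $a$. For $I\subseteq[j]$, put $Q_I=\prod_{a\in I}(1-\mathsf E_a)$, and write $Q=Q_{[j]}$. These are orthogonal projections, and $Q$ is the identity on $\mathcal H_j$. Each factor has norm at most $2$ on $\ell^1$. Norms here refer to counting measure.

**Lemma 4.2.** *Let $I\subseteq[j]$ have size $i\ge j/2$, and let $U\subseteq[n]$ have size $u\ge n-jL$. Let $\upsilon$ be the uniform probability measure on injections $I\to U$, regarded as a function on $[n]^I$. Then $\|Q_I\upsilon\|_1\le C^jn^{-\eta j/8}$.*

*Proof.* Let $Y,Y'$ be independent with law $\upsilon$, and put $(u)_l=u(u-1)\cdots(u-l+1)$. By Cauchy–Schwarz,
$$\|Q_I\upsilon\|_1^2\le n^i\langle\upsilon,Q_I\upsilon\rangle=\mathbb E\prod_{a\in I}\big(n\mathbf 1_{Y_a=Y'_a}-1\big)=\sum_{l=0}^i\binom il(-1)^{i-l}\frac{n^l}{(u)_l}.$$
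Let $\Lambda$ be a sum of $u+1$ independent standard exponential variables. Since $\mathbb E\Lambda^{-l}=1/(u)_l$ for $l\le u$, the last sum equals $\mathbb E(n/\Lambda-1)^i$.

Bernstein's inequality gives $\|\Lambda-\mathbb E\Lambda\|_{L^{2i}}\le C(\sqrt{in}+i)$. Also $|\mathbb E\Lambda-n|\le jL\le2iL$. Hence $\|\Lambda-n\|_{L^{2i}}\le C\sqrt{in}$. For large $n$, we have $\mathbb E\Lambda^{-2i}=1/(u)_{2i}\le(2/n)^{2i}$. A second application of Cauchy–Schwarz gives
$$\mathbb E|n/\Lambda-1|^i\le(Ci/n)^{i/2}.$$
Take square roots, and use $j/2\le i\le n^{1-\eta}$. ∎

*Proof of Theorem 1.4(2).* For $X\in[n]_j$, let $\nu_X$ be the law of $wX$.

Condition on the first $L-1$ rounds. They determine the set $I$ of points whose last step is free, and the final positions of all other points. The final positions of the points in $I$ form a uniform injection into a set of size at least $n-jL$. Apply Lemma 4.2 when $|I|>j/2$, and the trivial bound $2^j$ otherwise. By Lemma 4.1,
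$$\|Q\nu_X\|_1\le C^jn^{-\eta j/8}.\tag{4.1}$$

Since $w$ permutes $[n]_j$, we have $\sum_X\nu_X=\mathbf 1_{[n]_j}$. Also $|Q\nu_X|\le\prod_a(1+\mathsf E_a)\nu_X$ pointwise. Thus, for every $Y\in[n]^j$,
$$\sum_X|Q\nu_X(Y)|\le2^j.\tag{4.2}$$

The space $\mathcal H_j$ is invariant under $S_n$ and fixed pointwise by $Q$. So the expectation of $w$ acts on it by
$$\varphi\longmapsto\sum_X\varphi(X)\,Q\nu_X.$$
By (4.1), (4.2) and the Schur test, this operator has norm at most $C^jn^{-\eta j/16}$. For $n\ge n_0(L,\eta)$, this is at most $n^{-\eta j/20}$. Every irreducible representation of level $j$ occurs in $\mathcal H_j$, which completes the proof. ∎
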